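\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\title[Integral Hodge classes on products of elliptic curves]{On the integral Hodge conjecture for products of elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\DeclareMathOperator{\Hdg}{Hdg}
\DeclareMathOperator{\Ab}{Ab}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
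\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{abstract}
We prove the integral Hodge conjecture, in every codimension, for any product of complex elliptic curves each of which has real $j$--invariant or complex multiplication. This includes all products of elliptic curves defined over $\bQ$. The integral Hodge classes are spanned by abelian subvarieties, although they need not be generated by divisors. For an arbitrary product of elliptic curves we show that the conjecture holds at a prime $p$ unless the field of $j$--invariants contains the quadratic field of conductor $p$ (conductor $4$ if $p=2$).
\end{abstract}

\maketitle

\section{Introduction}

For a smooth complex projective variety $X$, let $Z^{2r}(X)$ denote the group of integral Hodge classes in $H^{2r}(X,\bZ)$ modulo the classes of algebraic cycles. The integral Hodge conjecture for $X$ is the assertion that these groups vanish. It is true for $r=1$ by the Lefschetz $(1,1)$ theorem, and it is true for abelian threefolds (see \cite{Grabowski}). Beckmann and de Gaay Fortman proved it for curve classes on any product of Jacobians (see \cite{BG}, Theorem 1.2). On the other hand, Engel, de Gaay Fortman and Schreieder showed that if $X$ is a very general principally polarized abelian variety of dimension $g\ge 4$, then $Z^{2r}(X)$ has even order for all $2\le r\le g-1$ (see \cite{EGS}, Theorem 1.1). This leaves the problem of deciding which abelian varieties satisfy the conjecture.

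\medskip

Here we study products of elliptic curves $X=E_1\times\dots\times E_n$. By work of Tate and Imai their rational Hodge classes are generated by divisors (see \cite{Imai} and \cite{Gordon}, Section 3), so the groups $Z^{2r}(X)$ are finite. The results above give their vanishing for $r=1$ and $r=n-1$, but they do not apply in the range $2\le r\le n-2$. The difficulty comes from factors which are isogenous but not isomorphic. Products of divisors on such factors can be congruent to one another, and each congruence produces a new integral Hodge class. This happens already for four curves defined over $\bR$ (Example \ref{ex:four}). Our main result is the following.

\begin{theoremA}
Let $E_1,\dots,E_n$ be complex elliptic curves, each of which has real $j$--invariant or complex multiplication. Then every integral Hodge class on $X=E_1\times\dots\times E_n$ is an integral linear combination of classes of abelian subvarieties. In particular $Z^{2r}(X)=0$ for all $r$.
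\end{theoremA}

\noindent There is no restriction on the number of factors or on the isogenies between them. Thus the integral Hodge conjecture holds for the complexification of every product of elliptic curves over $\bQ$ or $\bR$.

\medskip

Theorem A is deduced from a statement about arbitrary products, one prime at a time. Put $p^*=(-1)^{(p-1)/2}p$ for an odd prime $p$, and $2^*=-1$.

\begin{theoremB}
Let $X$ be a product of complex elliptic curves, let $K\subset\bC$ be the field generated by the $j$--invariants of the factors without complex multiplication, and let $p$ be a prime. Suppose that $K$ has a real embedding, or that $p^*$ is not a square in $K$. Then the classes of abelian subvarieties span a subgroup of finite index prime to $p$ in the group of integral Hodge classes. In particular $Z^{2r}(X)$ has no $p$--torsion.
\end{theoremB}

\noindent For example, the conjecture holds for $X$ whenever $K$ has no quadratic subfield. We do not settle it at the primes excluded in Theorem B, so the case of a completely general product remains open. Our argument for curves with complex multiplication also yields an integral form of Spiess's theorem on the Tate conjecture (Corollary \ref{cor:tate}).

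\medskip

The proof regards isogenous elliptic curves as vertices in the tree of lattices in $\bQ_p^2$, and Hodge classes as $SL_2$--invariant polynomials with an integrality condition at each vertex. Abelian subvarieties correspond to certain determinants. Under the hypotheses of Theorem B the vertices lie on a line in the tree, except that for $p=2$ they may be at distance one from it, and we show that determinants span the integral invariants of such a configuration. The determinants we need are of Vandermonde type. They are close relatives of the generators found by Castravet and Tevelev for the invariants of a Nagata action \cite{CT}, whose degenerations along trivalent trees were studied by Sturmfels and Xu \cite{SX}. We need an integral statement which also allows interior vertices of the tree, and we prove it directly.

\section{Hodge Classes and Determinants}

We first translate the problem into one about polynomials over $\bZ_p$. It is convenient to work in homology. Let $\Hdg(X)\subset H_*(X,\bZ)$ be the group of integral Hodge classes and let $\Ab(X)\subset \Hdg(X)$ be the span of the classes of abelian subvarieties. For $X=E_1\times\dots\times E_n$ we write $\Lambda_i=H_1(E_i,\bZ)$, so that
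$$H_*(X,\bZ)=\bigwedge\nolimits^*(\Lambda_1\oplus\dots\oplus\Lambda_n)=\bigotimes_{i=1}^n\big(\bZ[0]\oplus\Lambda_i\oplus\bZ[E_i]\big).$$
The component of a class in $\Lambda_1\otimes\dots\otimes\Lambda_n$ will be called its \textbf{multilinear part}.

\begin{lemma}\label{lem:kunneth}
The multilinear part of an element of $\Ab(X)$ lies in $\Ab(X)$.
\end{lemma}
\begin{proof}
Fix $i$, let $\pi_0,\pi_1,\pi_2$ be the projections onto the three summands of the $i$-th factor, and let $Y$ be an abelian subvariety. The map $\pi_0$ is induced by the endomorphism which sets the $i$-th coordinate to zero, so $\pi_0[Y]\in\Ab(X)$. If $Y\to E_i$ is zero, then $\pi_2[Y]=0$. Otherwise its kernel consists of finitely many translates of an abelian subvariety $Y'$, and $\pi_2[Y]$ is a multiple of $[Y'\times E_i]$. Hence $\pi_1=1-\pi_0-\pi_2$ preserves $\Ab(X)$.
\end{proof}

The Hodge group of an elliptic curve $E$ is $SL(H_1(E,\bQ))$ if $E$ has no complex multiplication, and it is the torus of elements of norm one in $\End(E)\otimes\bQ$ otherwise. By Imai's theorem, the Hodge group of a product of pairwise non-isogenous elliptic curves is the product of their Hodge groups (see \cite{Imai} and \cite{Gordon}, Section 3).

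\begin{lemma}\label{lem:reduce}
Suppose that for every set $J$ of indices such that the curves $E_i$, $i\in J$, are mutually isogenous, the Hodge classes in $\bigotimes_{i\in J}\Lambda_i$ lie in $\Ab(\prod_{i\in J}E_i)\otimes\bZ_p$. Then $\Ab(X)\otimes\bZ_p=\Hdg(X)\otimes\bZ_p$.
\end{lemma}
\begin{proof}
The Hodge structure $H_*(X,\bZ)$ is a direct sum of groups $\bigotimes_{i\in I}\Lambda_i$, each multiplied by classes $[0]$ or $[E_j]$ from the remaining factors. Divide $I$ into isogeny classes $J$. By Imai's theorem, the space of rational Hodge classes for $I$ is the tensor product of the corresponding spaces for the sets $J$. The same is true of integral classes, since a tensor product of saturated subgroups is saturated. Finally, a product of abelian subvarieties is an abelian subvariety.
\end{proof}

Fix a prime $p$ and assume that $E_1,\dots,E_n$ are isogenous. We use isogenies to identify all the spaces $H_1(E_i,\bQ)$ with a single space $H$. Then $N_i=\Lambda_i\otimes\bZ_p$ is a lattice in $V=H\otimes\bQ_p$. Note that the Hodge classes in $\Lambda_i\otimes\Lambda_j$ are the multilinear parts of graphs of homomorphisms $E_i\to E_j$. Therefore the next lemma disposes of curves with complex multiplication.

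\begin{lemma}\label{lem:cm}
Let $A$ be a quadratic \'etale algebra over $\bQ_p$, let $U$ be its torus of elements of norm one, and let $N_1,\dots,N_n$ be lattices in $A$. Then the module of $U$--invariant tensors lying in $N_1\otimes\dots\otimes N_n$ is spanned by products of $U$--invariant tensors lying in the modules $N_i\otimes N_j$.
\end{lemma}
\begin{proof}
There are no invariants unless $n$ is even, and then they have rank $\binom{n}{n/2}$. Let $\bZ_p[\omega]$ be the maximal order of $A$. The representation $A$ of $U$ is self-dual, and every lattice in $A$ is a multiple of an order by an element of $A^\times$. So we may regard $N_i$ as the dual of $\bZ_p+\bZ_p\,p^{s_i}\omega$, and after renumbering $s_1\le\dots\le s_n$. Evaluation at the points $x_i=1+p^{s_i}u_i\omega$ identifies $\bigotimes N_i$ with the polynomials over $\bZ_p$ of degree at most one in each $u_i$. For $i<j$ we have
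$$x_i\bar x_j=e_{ij}+p^{s_i}b_{ij}\,\omega,\qquad b_{ij}=u_i-p^{s_j-s_i}u_j,$$
where $e_{ij}\in\bZ_p[u_i,u_j]$ has constant term $1$. Both $e_{ij}$ and $b_{ij}$ are invariant elements of $N_i\otimes N_j$.

By the ballot theorem there are $\binom{n}{n/2}$ sets $S\subset\{1,\dots,n\}$ which contain at most half of each interval $\{i,\dots,n\}$. For such a set, match the elements $i\in S$ with distinct elements $j\notin S$ so that $j>i$, and pair off the remaining indices in any way. Multiply the $b_{ij}$ for the pairs of the first kind and the $e_{ij}$ for those of the second. Among the terms of lowest degree in this product, the lexicographically largest is $\prod_{i\in S}u_i$, with coefficient $1$. Hence these products are linearly independent modulo $p$, and they form a basis of the invariants.
\end{proof}

We turn to curves without complex multiplication. A choice of basis identifies $V$ with the space $\bQ_p\oplus\bQ_pz$ of polynomials of degree at most one, and $\mathrm{Sym}^{k_1}V\otimes\dots\otimes\mathrm{Sym}^{k_n}V$ with the polynomials of degree at most $k_i$ in $z_i$. The multiplication map between symmetric powers is given by setting two variables equal. Up to a power of $p$, every lattice in $V$ has the form
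$$N=\bZ_p+\bZ_p\,u,\qquad u=(z-x)/p^s\qquad(x\in\bQ_p,\ s\in\bZ).$$
We call $u$ a coordinate for $N$. By rescaling the identifications $H_1(E_i,\bQ)\cong H$ we may always assume that the $N_i$ have this form.

\begin{definition}
A polynomial in $z_1,\dots,z_{2c}$ is \textbf{determinantal} if it is a scalar multiple of
$$F_M=\det\begin{pmatrix}M\\ M\cdot\diag(z_1,\dots,z_{2c})\end{pmatrix}$$
for some $c\times 2c$ matrix $M$ over $\bQ_p$. For $c=0$ this means that it is a constant.
\end{definition}

A determinantal polynomial is an $SL(V)$--invariant element of $V^{\otimes 2c}$. The simplest non-constant example is $z_1-z_2$. Using block diagonal matrices we see that a product of determinantal polynomials in disjoint sets of variables is determinantal.

\begin{definition}
A \textbf{system} is a finite list of pairs $(N_i,k_i)$, where $N_i$ is a lattice with coordinate $u_i$ and $k_i\ge0$ is an integer. Let $L$ be the module of $SL(V)$--invariants in $\bigotimes\mathrm{Sym}^{k_i}V$ which have coefficients in $\bZ_p$ as polynomials in the $u_i$. Now take $k_i$ separate copies of each variable $u_i$, and consider the determinantal polynomials in all these copies which have coefficients in $\bZ_p$. Let $D\subset L$ be the span of the polynomials obtained from them by setting each copy equal to $u_i$. The system is \textbf{complete} if $D=L$.
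\end{definition}

For the system $(N_1,1),\dots,(N_n,1)$ attached to our curves, $L$ is the $\bZ_p$--span of the Hodge classes in $\Lambda_1\otimes\dots\otimes\Lambda_n$. To realize its determinantal elements by abelian subvarieties we need a fact about matrices. It is an instance of weight splitting for valuated matroids (see \cite{Murota}), and we include a short proof.

\begin{lemma}\label{lem:minors}
Let $B$ be a square matrix over $\bQ_p$ whose principal minors lie in $\bZ_p$. Then there are integers $m_i$ such that $p^{m_i-m_j}B_{ij}\in\bZ_p$ for all $i,j$.
\end{lemma}
\begin{proof}
Give the directed edge $i\to j$ the weight $v_p(B_{ij})$. If no cycle has negative weight, we can take $m_j$ to be the least weight of a path ending at $j$, the empty path included.

Suppose there is a cycle of negative weight. Choose one with the least possible number $h$ of vertices, and let $J$ be its vertex set. Let $C$ be a cycle with vertex set $J$ of least weight $w<0$. In the expansion of the principal minor on $J$, every permutation with more than one cycle contributes an element of $\bZ_p$. As the minor is integral, there must be a second cycle $C'$ with vertex set $J$ and weight $w$. An edge of $C'$ which is not in $C$ forms, with part of $C$, a cycle of length less than $h$. Remove this cycle from $C+C'$. What remains has fewer than $2h$ edges and decomposes into cycles, at most one of which has length $h$. All shorter cycles have non-negative weight, so $2w\ge w$, a contradiction.
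\end{proof}

\begin{proposition}\label{prop:algebraic}
Let $E_1,\dots,E_n$ be isogenous curves without complex multiplication. If the system $(N_1,1),\dots,(N_n,1)$ is complete, then $L\subset\Ab(X)\otimes\bZ_p$.
\end{proposition}
\begin{proof}
We may assume that $n=2c$, as otherwise $L=0$. Let $F\in L$ be a multiple of $F_M$ which is not divisible by $p$. By Nakayama's lemma and Lemma \ref{lem:kunneth}, it is enough to find an abelian subvariety whose multilinear part is congruent modulo $p$ to a unit multiple of $F$.

Choose bases $e_i,f_i$ of $N_i$ so that the coefficient of $e_1\otimes\dots\otimes e_n$ in $F$ is a unit. Let $W\subset\bQ_p^n$ be the row space of $M$. The subspace $V\otimes W\subset V^n$ has dimension $n$, and its top exterior power has a generator with multilinear part $F_M$. Hence $V\otimes W$ has a basis of the form
\begin{equation}\label{eq:graph}
e_i+\sum_jB_{ij}f_j,\qquad i=1,\dots,n.
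\end{equation}
The multilinear part of the wedge product of these vectors is a unit multiple of $F$, and its coefficients are the principal minors of $B$. Take integers $m_i$ as in Lemma \ref{lem:minors} and multiply the $i$-th coordinate of $W$ by $p^{-m_i}$. This replaces $B_{ij}$ by $p^{m_i-m_j}B_{ij}$ and does not change the principal minors. So we may assume that $B$ is integral.

Next we replace $W$ by a nearby subspace defined over $\bQ$, without changing $B$ modulo $p$. Then $H\otimes W$ is a Hodge substructure of $H_1(X,\bQ)$ and defines an abelian subvariety $Y$. The vectors \eqref{eq:graph} span a saturated submodule of $\bigoplus N_i$, so they form a basis of $H_1(Y,\bZ_p)$. Their wedge product is therefore a unit multiple of $[Y]$.
\end{proof}

\section{Invariants of Lattices Near a Line}

For $s\in\bZ$ consider the lattices
$$T_s=\bZ_p+\bZ_p\,\frac{z}{p^s},\qquad T'_s=\bZ_p+\bZ_p\,\frac{z-p^s}{p^{s+1}}.$$
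In the tree of homothety classes of lattices the $T_s$ form a line, and $T'_s$ is a neighbour of $T_s$ off this line. The goal of this section is to prove

\begin{theorem}\label{thm:local}
Every system whose lattices are among the $T_s$ and $T'_s$ is complete.
\end{theorem}

\begin{lemma}\label{lem:merge}
It suffices to prove Theorem \ref{thm:local} for systems in which no lattice is repeated.
\end{lemma}
\begin{proof}
Pairs with $k_i=0$ can be added or deleted freely. We use induction on $\sum k_i+|\{i:k_i>0\}|$. Suppose that $N_1=N_2$, with the same choice of coordinate, and that $k_1,k_2>0$. Let $F\in L$. Setting $u_1=u_2$ gives an integral invariant for the system in which the first two pairs are merged into $(N_1,k_1+k_2)$. That system is complete by induction, so there is a $G\in D$ which agrees with $F$ when $u_1=u_2$. Then $F-G=(u_1-u_2)F'$, where $F'$ is an integral invariant for the system with $k_1$ and $k_2$ lowered by one. This system is also complete, and $u_1-u_2$ is determinantal. Hence $F\in D$.
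\end{proof}

After multiplying $z$ by a power of $p$, we may now assume that the system consists of the pairs $(T'_v,k_v)$ and $(T_v,l_v)$ for $v=1,\dots,q$, where $k_v,l_v\ge0$ and $\sum(k_v+l_v)=2c$. We refer to $v$ as a \textbf{position}. Write the variable $z$ belonging to $T'_v$ as $p^vy_v$, and the one belonging to $T_v$ as $p^vt_v$. Thus $L$ consists of the invariants which are integral in the coordinates $t_v$ and $(y_v-1)/p$. Let $L_0\subset L$ consist of those which are integral in $t_v$ and $y_v$. We will compare $L$ with $L_0$ by means of the ideal
$$I=(y_1-1,\dots,y_q-1)\subset\bF_p[y_1,t_1,\dots,y_q,t_q].$$
The following determinants are the building blocks.

\begin{lemma}\label{lem:chain}
Let $s_1<\dots<s_{2h}$ be integers and write $z_i=p^{s_i}w_i$. There is a determinantal polynomial $\Phi\in\bZ_p[w_1,\dots,w_{2h}]$ which lies in the ideal $(p,w_2-1,\dots,w_{2h-1}-1)^{h-1}$ and satisfies
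$$\Phi\equiv w_1\prod_{i=1}^{h-1}(w_{2i+1}-w_{2i})\pmod p.$$
\end{lemma}
\begin{proof}
For $h=1$ take $\Phi=p^{-s_1}(z_1-z_2)$. Let $h\ge2$, put $x_i=p^{s_i}$, and let $M$ have the rows $(x_i^e)_i$ for $0\le e<h$. After row operations, $F_M$ is up to sign the determinant with rows
$$(x_i^hw_i)_i,\qquad (x_i^e)_i\ \text{ and }\ (x_i^e(w_i-1))_i\quad(1\le e<h),\qquad (1)_i.$$
A term in its expansion takes from the $i$-th column a power $x_i^{e_i}$, where $(e_i)$ is a rearrangement of $(e_i^0)=(h,h-1,h-1,\dots,1,1,0)$. Let $\Phi=\pm p^{-\sum s_ie^0_i}F_M$. The corresponding term of $\Phi$ carries the power of $p$ with exponent
\begin{equation}\label{eq:abel}
\sum_is_i(e_i-e_i^0)=\sum_{b=1}^{2h-1}(s_{b+1}-s_b)\sum_{i\le b}(e_i^0-e_i).
\end{equation}
The inner sums are non-negative, and they all vanish only if $(e_i)=(e_i^0)$. So $\Phi$ is integral, and for a suitable sign it has the stated reduction.

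Each term also contains $h-1$ factors $w_i-1$ with distinct indices $i$. If $w_1-1$ is among them, then $e_1<h$ and the summand $b=1$ in \eqref{eq:abel} is positive. If $w_{2h}-1$ is among them, then $e_{2h}>0$ and the summand $b=2h-1$ is positive. Thus each of these two factors comes with its own factor of $p$, and every term lies in the stated ideal.
\end{proof}

Next we describe the reduction of $L_0$ modulo $p$. For the sake of an induction we place it in a family of spaces indexed by $\gamma=(\gamma_1,\dots,\gamma_q)\in\bZ_{\ge0}^q$. Given $d\in\bZ_{\ge0}^q$ with $\sum d_v=c$, write $d_{<v}=d_1+\dots+d_{v-1}$ and
$$j_v=\max(0,\ \gamma_v-2d_{<v}-d_v).$$

\begin{definition}
Let $P_d(\gamma)$ be the space of polynomials over $\bF_p$ which, for each $v$, are homogeneous of degree $d_v$ in $(y_v,t_v)$, have degree at most $k_v$ in $y_v$ and at most $l_v$ in $t_v$, and are divisible by $(y_v-t_v)^{j_v}$. Let $P(\gamma)=\bigoplus_dP_d(\gamma)$. A \textbf{pattern} for $\gamma$ is a pair $\Delta=(d,a)$ with $d$ as above and $a\in\bZ^q$, such that
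\begin{equation}\label{eq:pattern}
\max(0,d_v-l_v)\le a_v\le\min(d_v,k_v)-j_v\qquad\text{for all }v.
\end{equation}
\end{definition}

For a pattern put $b_v=d_v-j_v-a_v$ and $a'_v=k_v-j_v-a_v$. The products
$$\mu_\Delta=\prod_vy_v^{a_v}t_v^{b_v}(y_v-t_v)^{j_v}$$
form a basis of $P(\gamma)$. We modify this basis using the bracket matching of Greene and Kleitman \cite{GK}. Place $a_v$ plus signs and $a'_v$ minus signs at position $v$. For $v=q,\dots,1$ in turn, \textbf{link} as many of the minus signs at $v$ as possible to distinct plus signs at later positions which are not yet linked; any fixed choice will do. If $n_v$ minus signs are linked at $v$, and $o_v$ plus signs at positions $\ge v$ are unlinked after this step, then $o_{q+1}=0$ and
\begin{equation}\label{eq:recursion}
n_v=\min(a'_v,o_{v+1}),\qquad o_v=o_{v+1}-n_v+a_v.
\end{equation}
The \textbf{weight} $|\Delta|=\sum n_v$ is the number of links. From \eqref{eq:recursion} we get $o_1=\max_r\big(\sum_{v\le r}a_v-\sum_{v<r}a'_v\big)$, with $1\le r\le q$. Since $|\Delta|=\sum a_v-o_1$, it follows that
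\begin{equation}\label{eq:weight}
|\Delta|=\min_{1\le r\le q}\Big(\sum_{v<r}a'_v+\sum_{v>r}a_v\Big).
\end{equation}

Let $f_\Delta$ be obtained from $\mu_\Delta$ by replacing one factor $y_w$ by $y_w-y_v$ for each link from position $v$ to position $w>v$. Clearly $f_\Delta\in I^{|\Delta|}$, and its degree in $y_v$ is at most $a_v+j_v+n_v\le k_v$. When we expand the new factors, each term arises from $\mu_\Delta$ by moving degree to earlier positions, and this cannot decrease any of the numbers $2d_{<v}+d_v$. Hence
\begin{equation}\label{eq:triangular}
f_\Delta\in\mu_\Delta+\bigoplus_{d'>d}P_{d'}(\gamma),
\end{equation}
where the order is lexicographic. In particular the $f_\Delta$ also form a basis of $P(\gamma)$.

\begin{proposition}\label{prop:order}
For all $\gamma$ and $m$, the polynomials $f_\Delta$ with $|\Delta|\ge m$ form a basis of $P(\gamma)\cap I^m$.
\end{proposition}
\begin{proof}
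Fix $m$ and let $\nu(\gamma)$ be the number of patterns of weight at least $m$. We must show that $\dim (P(\gamma)\cap I^m)\le \nu(\gamma)$, and we use induction on $\sum\gamma_v$.

Let $\gamma=0$, so that all $j_v$ vanish, and write $\eta_v=y_v-1$. The part of $f_\Delta$ of lowest degree in $\eta$ is $\prod t_v^{b_v}\prod(\eta_w-\eta_v)$, the second product being taken over the links. Its lexicographically largest monomial is $\prod t_v^{b_v}\eta_v^{n_v}$. It is enough to show that these monomials are distinct, for then the parts of lowest degree are linearly independent. Suppose that $\Delta\ne\tilde\Delta$ have the same numbers $b_v$ and $n_v$. Then $o_1=c-\sum b_v-\sum n_v=\tilde o_1$. Let $v$ be the largest position with $a_v\ne\tilde a_v$, say $a_v>\tilde a_v$, so that $o_v>\tilde o_v$. If $o_{w+1}>\tilde o_{w+1}$ for some $w$, then $n_w\le\tilde o_{w+1}<o_{w+1}$. By \eqref{eq:recursion} this forces $a'_w=n_w\le\tilde a'_w$, whence $a_w\ge\tilde a_w$ and $o_w>\tilde o_w$. Descending to $w=1$ we reach a contradiction.

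Now assume the result for $\gamma$, and let $\gamma^+$ be obtained by raising $\gamma_v$ by one. Call $d$ \emph{tight} if $\gamma_v\ge2d_{<v}+d_v$. In passing to $\gamma^+$ the number $j_v$ increases by one for tight $d$, and none of the other numbers $j_w$ change. Group the patterns with tight $d$ into \emph{strings}, by fixing $d$ and all $a_w$ with $w\ne v$. In a string for $\gamma$, the number $a=a_v$ runs through an interval $[\alpha,\beta]$. By \eqref{eq:weight} the weight has the form
$$g(a)=\min(A_1+a,\ A_2,\ A_3-a),$$
where the three entries come from $r<v$, $r=v$ and $r>v$, and the first or last may be infinite. For $\gamma^+$, the number $a$ runs through $[\alpha,\beta-1]$ and $a'_v$ is smaller by one. So the weight becomes
$$\min(A_1+a,\ A_2,\ A_3-a-1)=\min(g(a),g(a+1)).$$
The set on which $g\ge m$ is an interval. Therefore $\nu(\gamma^+)=\nu(\gamma)-\rho$, where $\rho$ is the number of strings for $\gamma$ containing a pattern of weight at least $m$.

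Choose one such pattern $\Delta$ from each of these $\rho$ strings. For a tight $d$, consider the linear map on $P_d(\gamma)$ which divides by $(y_v-t_v)^{j_v}$ and then sets $y_v=t_v=1$. It kills $P_d(\gamma^+)$, and it sends the chosen $\mu_\Delta$ in $P_d(\gamma)$ to linearly independent polynomials. By \eqref{eq:triangular}, the $\rho$ chosen elements $f_\Delta\in P(\gamma)\cap I^m$ are linearly independent modulo $P(\gamma^+)$. Thus
$$\dim(P(\gamma^+)\cap I^m)\le\dim(P(\gamma)\cap I^m)-\rho\le\nu(\gamma^+).\qedhere$$
\end{proof}

From now on we take $\gamma_v=\sum_{w\le v}(k_w+l_w)$.

\begin{lemma}\label{lem:lift}
The module $L_0$ has a basis $(G_\Delta)$, indexed by the patterns, such that $G_\Delta$ reduces to $f_\Delta$ modulo $p$ and $p^{-|\Delta|}G_\Delta\in D$.
\end{lemma}
\begin{proof}
Take $k_v$ copies of $y_v$ and $l_v$ copies of $t_v$. Given $\Delta$, form $j_v$ pairs at position $v$, each consisting of a copy of $y_v$ and a copy of $t_v$. The remaining copies of $y_v$ carry the $a_v$ plus signs and $a'_v$ minus signs, together with their links. Give plus signs to $b_v$ of the remaining copies of $t_v$, and minus signs to the others. There are now $d_v-j_v$ plus signs and $k_v+l_v-d_v-j_v$ minus signs at $v$, so the two totals are equal. The inequality $j_v\ge\gamma_v-2d_{<v}-d_v$ says that the number of minus signs at positions $\le v$ is at most the number of plus signs at positions $<v$. Hence we can match each minus sign with its own plus sign at a strictly earlier position.

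This matching and the links together divide the signed variables into chains with signs $+,-,+,-,\dots,+,-$ at strictly increasing positions. In a chain $w_1,\dots,w_{2h}$ the links are the $h-1$ pairs $(w_{2i},w_{2i+1})$; in particular $w_2,\dots,w_{2h-1}$ are copies of variables $y_v$. Multiply the polynomials $\Phi$ of Lemma \ref{lem:chain} for all the chains and the differences $y_v-t_v$ for all the pairs. The product is determinantal. After division by $p^{|\Delta|}$ it is still integral in the copies of $t_v$ and $(y_v-1)/p$. Setting the copies equal, we obtain an element $G_\Delta\in L_0\cap p^{|\Delta|}D$ with reduction $f_\Delta$.

As the $f_\Delta$ are linearly independent, it remains to check that the number of patterns is the rank of $L_0$. By Pieri's rule this rank is the number of semistandard tableaux of shape $(c,c)$ in the alphabet $t_1<y_1<\dots<t_q<y_q$ with content $(l_1,k_1,\dots,l_q,k_q)$. Such a tableau is determined by its first row, which contains, say, $d_v-a_v$ letters $t_v$ and $a_v$ letters $y_v$. The content requires $0\le d_v-a_v\le l_v$ and $0\le a_v\le k_v$. Put $\delta_v=\gamma_v-2d_{<v}-d_v$. The columns increase strictly if and only if $a_v\le k_v-\delta_v$ (for the letter $t_v$) and $a_v\le d_v-\delta_v$ (for the letter $y_v$). Taken together these are the inequalities \eqref{eq:pattern}.
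\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Let $F\in L$ and choose $m\ge0$ with $p^mF\in L_0$. We prove that $F\in D$ by induction on $m$. For $m=0$ this follows from Lemma \ref{lem:lift}. Let $m>0$ and expand $p^mF$ in powers of the $y_v-1$. Since $F\in L$, the terms of degree less than $m$ have coefficients divisible by $p$. So the reduction of $p^mF$ lies in $I^m$, and by Lemma \ref{lem:lift} it lies in $P(\gamma)$. By Proposition \ref{prop:order} we can write
$$p^mF=\sum_{|\Delta|\ge m}\lambda_\Delta G_\Delta+pG,\qquad\lambda_\Delta\in\bZ_p,\quad G\in L_0.$$
Each $p^{-m}G_\Delta$ occurring here belongs to $D$. Hence $p^{1-m}G$ belongs to $L$, and it belongs to $D$ by induction. Therefore $F\in D$.
\end{proof}

\section{Galois Actions and Algebraic Cycles}

It remains to locate the lattices $N_i$ in the tree of $V$, for which we refer to \cite{Serre}, Chapter II, Section 1. Recall that the vertices at distance $e$ from a lattice $N$ correspond to the free rank one summands of $N/p^eN$. Every finite path without backtracking is contained in the line $\{T_s\}$ for a suitable basis $1,z$ of $V$.

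\begin{lemma}\label{lem:tree}
Let $N_1,\dots,N_n$ be lattices preserved by an element $\sigma\in GL(V)$. If $p$ is odd, assume that the characteristic polynomial of $\sigma$ is not a square modulo $p$. If $p=2$, assume that $\det\sigma\equiv3\pmod4$. Then for a suitable basis of $V$, each $N_i$ is homothetic to one of the lattices $T_s$ or $T'_s$.
\end{lemma}
\begin{proof}
The smallest subtree $\mathcal T$ containing the $N_i$ is fixed by $\sigma$. If $p$ is odd, then $\sigma$ is not a scalar on $N/pN$ for any vertex $N$ of $\mathcal T$, so it fixes at most two neighbours of $N$. Thus $\mathcal T$ is a path.

Let $p=2$, and call a vertex of $\mathcal T$ interior if it has at least two neighbours in $\mathcal T$. Every vertex of the ambient tree has exactly three neighbours, so $\sigma$ fixes all the neighbours of an interior vertex. If some $N$ had three interior neighbours, then $\sigma$ would fix every vertex at distance two from $N$. It would be a scalar on $N/4N$, and its determinant would be $1$ modulo $4$. Hence the interior vertices form a path, possibly empty, and $\mathcal T$ lies within distance one of a line $\{T_s\}$. The neighbours of $T_s$ are $T_{s-1}$, $T_{s+1}$ and $T'_s$.
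\end{proof}

\begin{theoremB}
Let $X$ be a product of complex elliptic curves, let $K\subset\bC$ be the field generated by the $j$--invariants of the factors without complex multiplication, and let $p$ be a prime. Suppose that $K$ has a real embedding, or that $p^*$ is not a square in $K$. Then $\Ab(X)$ has finite index prime to $p$ in $\Hdg(X)$.
\end{theoremB}
\begin{proof}
By Lemma \ref{lem:reduce} we need only consider Hodge classes in $\Lambda_1\otimes\dots\otimes\Lambda_n$ for mutually isogenous factors $E_1,\dots,E_n$. If they have complex multiplication, Lemma \ref{lem:cm} expresses these classes as $\bZ_p$--linear combinations of products of multilinear parts of graphs, and we conclude by Lemma \ref{lem:kunneth}.

Otherwise choose models of the $E_i$ over $K$, and let $\bar K$ be the algebraic closure of $K$ in $\bC$. The group $\Gal(\bar K/K)$ acts on the rational Tate module $V$ of $E_1$, and the determinant is the cyclotomic character. It acts on $\Hom_{\bar K}(E_i,E_1)\cong\bZ$ by signs, so it preserves the image $N_i\subset V$ of the Tate module of $E_i$.

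If $K$ has a real embedding, let $\sigma$ be a complex conjugation. Its eigenvalues on $V$ are $1$ and $-1$. If $p^*$ is not a square in $K$, choose $\sigma$ with $\sigma(\sqrt{p^*})=-\sqrt{p^*}$. Then $\det\sigma$ is a non-square modulo $p$ for odd $p$, and it is $3$ modulo $4$ for $p=2$. In every case Lemma \ref{lem:tree} applies. The system $(N_1,1),\dots,(N_n,1)$ is therefore complete by Theorem \ref{thm:local}, and Proposition \ref{prop:algebraic} finishes the proof.
\end{proof}

When $K\subset\bR$ the hypothesis is satisfied by every prime, and we obtain

\begin{theoremA}
If each factor of $X=E_1\times\dots\times E_n$ has real $j$--invariant or complex multiplication, then $\Hdg(X)=\Ab(X)$. In particular $X$ satisfies the integral Hodge conjecture in every codimension.
\end{theoremA}

\begin{example}\label{ex:four}
Divisors do not suffice in Theorem A. Let $\tau$ be a purely imaginary number with $\tau^2$ irrational, and let $E_i=\bC/(\bZ+\bZ\tau_i)$, where
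$$(\tau_1,\tau_2,\tau_3,\tau_4)=\big(8\tau,\ 2\tau-\tfrac12,\ \tau-\tfrac12,\ \tau\big).$$
These curves are isogenous, have real $j$--invariants, and have no complex multiplication. With $z=8\tau$ their $2$--adic lattices are $T_0,T'_1,T'_2,T_3$. Let $u_i$ stand for the period $\tau_i$, so that
$$z_1=u_1,\qquad z_2=2+4u_2,\qquad z_3=4+8u_3,\qquad z_4=8u_4.$$
The Hodge classes in $\Lambda_i\otimes\Lambda_j$ are generated by the primitive multiple of $z_i-z_j$. Hence the multilinear part of a product of two divisor classes is an integral combination of
$$F_1=\tfrac14(z_1-z_2)(z_3-z_4),\qquad F_2=\tfrac12(z_1-z_3)(z_2-z_4)$$
and $F_3=\tfrac12(z_1-z_4)(z_2-z_3)$. All three are congruent to $u_1$ modulo $2$. Therefore $\frac12(F_1-F_2)$ is an integral Hodge class, and we find
$$\tfrac12(F_1-F_2)\equiv1+u_1(u_2+u_3+u_4)\pmod 2.$$
So this class is not in the subring generated by divisors. By Theorem A it is an integral combination of classes of abelian surfaces.
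\end{example}

Finally we record a consequence of Lemma \ref{lem:cm} in positive characteristic. A Tate class will mean a class fixed by an open subgroup of the Galois group of a finite field of definition. Spiess proved that on a product of elliptic curves the Tate classes with $\bQ_\ell$--coefficients are generated by divisors (see \cite{Spiess}). The integral Tate conjecture for curve classes on these varieties is contained in \cite{BG}.

\begin{corollary}\label{cor:tate}
Let $X$ be a product of elliptic curves over the algebraic closure of a finite field, and let $\ell$ be a prime different from the characteristic. Then every Tate class in $H^{2r}(X,\bZ_\ell(r))$ is a $\bZ_\ell$--linear combination of products of divisor classes.
\end{corollary}
\begin{proof}
Let $N_i$ be the Tate module of the $i$-th factor. We argue as in Lemma \ref{lem:reduce}, with Spiess's theorem in place of Imai's, and reduce to classes in $N_1\otimes\dots\otimes N_n$ for an even number of mutually isogenous curves. The divisor classes in $N_i\otimes N_j$ span the saturated submodule $\Hom(E_i,E_j)\otimes\bZ_\ell$. For supersingular curves this is all of $N_i\otimes N_j$, and there is nothing more to prove. For ordinary curves it is the module of invariants of the norm one torus $U$ of $A=\End(E_1)\otimes\bQ_\ell$. By Spiess's theorem all the Tate classes in $N_1\otimes\dots\otimes N_n$ are then $U$--invariant, and Lemma \ref{lem:cm} applies.
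\end{proof}

\end{document}
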